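\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Smooth measures without approximation]{Nonhyperbolic smooth measures\\ without approximation:\\ a conservative counterexample\\ to Katok's conjecture}
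\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ergodic measures of volume-preserving systems with positive metric entropy. We prove that every closed connected manifold of dimension at least four carries a volume-preserving $C^\infty$ flow, and a volume-preserving $C^\infty$ diffeomorphism, for which the volume has positive entropy and is the only ergodic measure other than Dirac masses at fixed points. Thus a smooth nonhyperbolic measure of positive entropy need not be approximated by horseshoes, by periodic orbits, or by any other ergodic measures. In particular, Katok's intermediate entropy conjecture fails for conservative diffeomorphisms, even when the volume is the measure of maximal entropy. For flows, the bound on the dimension is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold and let $\vol$ be a probability measure on $M$ with smooth positive density. We are interested in the $C^\infty$ vector fields $X$ whose flow preserves $\vol$ and has the following properties:
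\begin{itemize}
\item[(S1)] The set $Z(X)$ of zeros of $X$ has volume zero.
\item[(S2)] Apart from $\vol$, the only ergodic probability measures of the flow are the Dirac masses at the points of $Z(X)$.
\item[(S3)] The entropy of $\vol$ is positive.
\end{itemize}
By the ergodic decomposition, (S1) and (S2) imply that $\vol$ is ergodic. These two properties hold for an irrational linear flow on a torus, while (S1) and (S3) hold for a conservative Anosov flow. The question is whether all three can hold together.

\begin{definition}[Solitary volume]
The volume is \emph{solitary} for $X$ if it is invariant and (S1) and (S2) hold. For a diffeomorphism $f$ the definition is the same, with the set $\Fix(f)$ of fixed points in place of $Z(X)$.
\end{definition}

We write $\cM_{\rm erg}(f)$ for the set of ergodic probability measures of $f$, with the weak$\ast$ topology, and $h(\mu)$ for the entropy of $\mu$. An ergodic measure is \emph{hyperbolic} if none of its Lyapunov exponents vanishes. For a flow, the exponent along the orbits is disregarded.

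\begin{remark}[Hyperbolic measures]\label{r.katok}
By Katok's theorem \cite{Kat80,KatHas95}, a hyperbolic ergodic measure of positive entropy of a $C^2$ diffeomorphism is approximated, weak$\ast$ and in entropy, by horseshoes. For $C^2$ flows, such a measure likewise gives rise to periodic orbits and horseshoes \cite{LiaYou12}. Hence (S1)--(S3) can only hold if the volume is nonhyperbolic.
\end{remark}

Much work has gone into removing hyperbolicity from Katok's theorem. D\'iaz, Gelfert, and Santiago \cite{DiaGelSan20} approximate every nonhyperbolic ergodic measure by horseshoes for partially hyperbolic diffeomorphisms with one-dimensional center, minimal strong foliations, and blender-horseshoes; see also \cite{DiaGelRam17,YanZha20}. A weaker conclusion was expected to hold with no geometric hypothesis. \emph{Katok's intermediate entropy conjecture} asserts that, for every $C^2$ diffeomorphism $f$ of a compact manifold, each number in $[0,h_{\rm top}(f))$ is the entropy of an ergodic measure. It was confirmed for certain skew products \cite{Sun10}, for ergodic toral automorphisms \cite{QuaSoo16}, and for classes of homogeneous systems \cite{GuaSunWu17}. Lin and Tian \cite{LinTia26} recently disproved it in every dimension at least three, by realizing prescribed entropy functions.

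To our knowledge, this leaves open what happens for \emph{smooth} measures. Here there is reason to expect some approximation theorem. Almost every point of a typical unstable manifold is then typical, so positive entropy offers many continuations of each orbit segment, and one could hope to build new measures by choosing among them. Our main result shows that there is no such theorem.

\begin{mtheorem}[Solitary volume with positive entropy]\label{t.main}
Let $M$ be a closed connected manifold of dimension at least four and let $\vol$ be a probability measure on $M$ with smooth positive density. There is a $C^\infty$ vector field on $M$ for which $\vol$ is solitary and has positive entropy.
\end{mtheorem}

Theorem~\ref{t.main} is deduced from Theorem~\ref{t.model}, which gives such a field on one particular manifold of each dimension. It has the following consequences for diffeomorphisms.

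\begin{mcorollary}[Diffeomorphisms]\label{c.diffeo}
For $M$ and $\vol$ as above, there is a $C^\infty$ diffeomorphism $f$ of $M$, isotopic to the identity, for which $\vol$ is solitary and has positive entropy.
\end{mcorollary}

\begin{mcorollary}[No approximation and no intermediate entropies]\label{c.gap}
Every diffeomorphism $f$ as in Corollary~\ref{c.diffeo} has the following properties:
\begin{enumerate}
\item $\vol$ is an isolated point of $\cM_{\rm erg}(f)$;
\item every proper compact invariant subset of $M$ has zero topological entropy;
\item $h(\vol)=h_{\rm top}(f)$, and no ergodic measure has entropy in the interval $(0,h_{\rm top}(f))$.
\end{enumerate}
\end{mcorollary}

\begin{remark}[Optimality]
By Ruelle's inequality, a measure of positive entropy has a positive and a negative exponent. For a flow in dimension at most three it is therefore hyperbolic, and by Remark~\ref{r.katok} the conclusion of Theorem~\ref{t.main} fails. In dimension four, the exponents of the volume in Theorem~\ref{t.main} must be $\chi,0,0,-\chi$ with $\chi>0$. So a single zero exponent transverse to the flow is enough to rule out all approximation.
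\end{remark}

\begin{remark}[Unique ergodicity]
Herman asked whether positive entropy is compatible with minimality or with strict ergodicity for diffeomorphisms; see \cite[p.~141]{Kat80} and \cite{Kat08}. He constructed a minimal example \cite{Her81}, and strictly ergodic homeomorphisms with positive entropy were obtained in \cite{BegCroLeR07}. In Corollary~\ref{c.diffeo}, every accumulation point of the empirical measures of \emph{every} orbit is a convex combination of $\vol$ and a measure on $\Fix(f)$. Thus an orbit can fail to be uniformly distributed only by lingering near fixed points.

Our examples are not uniquely ergodic: they have infinitely many fixed points, and the proof uses them. We do not know whether a volume-preserving $C^\infty$ diffeomorphism of a closed manifold can be uniquely ergodic and have positive entropy. Nor do we know whether Corollary~\ref{c.diffeo} holds in dimension three.
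\end{remark}

\subsection{Earlier constructions}
Several ingredients below are classical. Katok \cite{Kat79} slowed down a toral automorphism while keeping a smooth invariant measure. The transfer of a sufficiently flat system to an arbitrary manifold comes from \cite{Kat79,BriFelKat81}. Plugs with matched ends are due to Wilson \cite{Wil66}. Time changes with a zero were used to destroy invariant measures by Ohno \cite{Ohn80} and by Sun, Young, and Zhou \cite{SunYouZho09}. Controlling atypical blocks at all scales goes back to Hahn and Katznelson \cite{HahKat67}. Choosing a rational parameter last at each step is the method of Anosov and Katok \cite{AnoKat70}. What is new here is a smooth conservative mechanism that detects and delays every atypical orbit.

\subsection{Idea of the proof}
The flow is a suspension, with unbounded return time, of a circle extension of a hyperbolic toral automorphism. The circle coordinate is read as a sequence of digits, and each digit is a counter. The $n$th counter advances when the base orbit visits a set $B_n$. This set has tiny area, but for every other ergodic measure of the automorphism its measure tends to one. Each full turn of a counter is charged with a long delay. The mean delay is finite for the volume and infinite for all other measures of the return map, so those do not give probability measures for the flow.

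There are two difficulties. First, a counter must not disturb the finer digits. The cocycle must therefore be a step function, although the flow is smooth. We stop the flow along two segments, one stable and one unstable, and use coboundaries to move all discontinuities to these segments or close to them. Second, long delays must be produced by $C^\infty$-small perturbations. We insert them in nested \emph{pockets}, where the flow of the previous step is at rest.

\subsection*{Organization of the paper}
Section~\ref{s.counters} describes the circle extension. In Section~\ref{s.walls} we realize its cocycle by a smooth flow, and in Section~\ref{s.pockets} we produce the delays. These are combined in Section~\ref{s.model}, where all quantifiers are chosen. Theorem~\ref{t.main} is proved in Section~\ref{s.manifolds} and the corollaries in Section~\ref{s.cor}.

\section{Counters over a toral automorphism}\label{s.counters}

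Let $\T=\R/\Z$. Consider the automorphism $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\T^2$, its eigenvalue $\lambda>1$, and the Haar measure $m$. Let $W^{\rm s}$ and $W^{\rm u}$ be the stable and unstable manifolds of $0$ and put
\[
\Omega\eqdef\T^2\setminus(W^{\rm s}\cup W^{\rm u}).
\]
A \emph{rectangle} is a closed embedded parallelogram with sides along the eigendirections. By \cite{AdlWei70}, $A$ has a generating Markov partition into rectangles with stable sides in $W^{\rm s}$ and unstable sides in $W^{\rm u}$. It identifies $(\Omega,A,m)$ with an invariant subset of full measure of a mixing subshift of finite type, equipped with its Parry measure. A \emph{cylinder set} is a nonempty set of sequences defined by conditions on finitely many symbols. We use the same letter for its trace on $\Omega$. This is the trace of a finite union of rectangles with disjoint interiors and with sides in $W^{\rm s}$ and $W^{\rm u}$ as above.

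\subsection{Atypical sets}

\begin{lemma}[Atypical sets]\label{l.atypical}
For every $n\ge1$ there are a cylinder set $B_n$ of arbitrarily small measure and an integer $\ell_n\ge n$ such that:
\begin{itemize}
\item[(a)] every sequence of the subshift visits $B_n$ at least once in any $\ell_n$ consecutive iterates;
\item[(b)] $B_n$ contains every sequence whose first $\ell_n$ iterates visit some cylinder $[\omega_0\ldots\omega_{k-1}]$, $k\le n$, with a frequency that differs from its measure by more than $1/n$.
\end{itemize}
For any such choice of $(B_n)_n$, every ergodic measure $\nu\ne m$ on $\Omega$ satisfies $\nu(B_n)\to1$.
\end{lemma}

\begin{proof}
Take a cylinder $C$ of small measure. Let $B_n$ be the union of $C$, the set of sequences whose first $\ell_n$ iterates miss $C$, and the set described in (b). Then (a) and (b) hold. By Birkhoff's theorem, the last two sets have small measure if $\ell_n$ is large. If $\nu\neq m$, then $\nu$ and $m$ differ on some cylinder. By (b) and Birkhoff's theorem, $\nu$-almost every point lies in $B_n$ for all large $n$.
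\end{proof}

\subsection{The circle extension and its layers}
Fix $B_n$ and $\ell_n$ as in Lemma~\ref{l.atypical}, and positive numbers $a_n$. Put $a_0=\ell_0=1$ and $g_0=0$, and define recursively
\begin{equation}\label{e.Lg}
L_n\eqdef 2g_{n-1}+3,\qquad g_n\eqdef\Big(\frac{a_{n-1}}{a_n}+1\Big)\ell_n+g_{n-1}.
\end{equation}
We assume that for every $n\ge1$
\begin{equation}\label{e.an}
\frac{a_{n-1}}{a_n}\in\Z,\qquad L_na_n<a_{n-1},\qquad 2\ell_{n-1}a_n\le a_{n-1}.
\end{equation}
In particular $\sum_{i\ge n}a_i\le2a_n$. Define $F\colon\Omega\times\T\to\Omega\times\T$ by
\[
F(p,\varphi)\eqdef(Ap,\varphi+c(p)),\qquad c\eqdef\sum_{n\ge1}a_n\one_{B_n}.
\]
Let $G_0=\{0\}\subset\T$ and $G_n=G_{n-1}+a_n\{0,\ldots,L_n-1\}$, so that $G_n\subset a_n\Z/\Z$. The $n$th \emph{layer} is $\Lambda_n\eqdef G_n+[0,a_n)$. Thus $\Lambda_0=\T$ and
\begin{equation}\label{e.layer}
\Lambda_n=G_{n-1}+[0,L_na_n)\quad\text{for }n\ge1.
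\end{equation}
Finally, let
\[
B_n'\eqdef\bigcup_{0\le s\le g_{n-1}}A^s(B_n).
\]
The next result says that each turn of the $n$th counter is registered by a visit to $B_n'\times\Lambda_n$.

\begin{proposition}[Every turn is registered]\label{p.counter}
Every $F$-invariant probability measure $\nu$ satisfies
\[
\nu(B_n'\times\Lambda_n)\ge\frac{a_n}{a_{n-1}}\,\nu(B_n\times\T)\quad\text{for every }n\ge1.
\]
\end{proposition}

\begin{proof}
We prove at the same time, by induction, that every orbit visits $\Omega\times\Lambda_n$ in every time interval $[i,i+g_n]$. This is trivial for $n=0$. Assume it for $n-1$ and consider an orbit $(p_j,\varphi_j)_{j\ge0}$. Let $\psi_0\in\R$ be a lift of $\varphi_0$ and put
\[
\psi_{j+1}=\psi_j+\sum_{i\ge n}a_i\one_{B_i}(p_j).
\]
By \eqref{e.an}, $\varphi_j\equiv\psi_j$ modulo $a_{n-1}$. Call $j$ \emph{active} if $p_j\in B_n$. The increment $\psi_{j+1}-\psi_j$ lies in $[a_n,2a_n]$ if $j$ is active, and in $[0,2a_{n+1}]$ otherwise.

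Take $b\in a_{n-1}\Z$ with $b>\psi_0$. Let $i_0$ be the first time with $\psi_{i_0}\ge b$ and let $i\ge i_0$ be the next active time. Then $\psi_{i_0}-b<2a_n$, and $i-i_0<\ell_n$ by Lemma~\ref{l.atypical}(a). Hence
\[
\psi_i-b<2a_n+2\ell_na_{n+1}\le3a_n.
\]
By induction there is $j\in[i,i+g_{n-1}]$ with $\varphi_j\in\Lambda_{n-1}$, and
\[
0\le\psi_j-b<(3+2g_{n-1})a_n=L_na_n<a_{n-1}.
\]
So $\psi_j-b$ is the residue of $\varphi_j$ modulo $a_{n-1}$. Since $\varphi_j\in G_{n-1}+[0,a_{n-1})$, formula \eqref{e.layer} gives $\varphi_j\in\Lambda_n$. Also $p_j\in B_n'$, because $i$ is active. Different values of $b$ give different times $j$.

For the least $b$ we have $i_0\le(a_{n-1}/a_n)\ell_n$, and hence $j\le g_n$. This completes the induction. Moreover, if there are $k$ active times in $[0,N)$, then $(\psi_0,\psi_N]$ contains at least $ka_n/a_{n-1}-1$ values of $b$. Each gives a visit to $B_n'\times\Lambda_n$ at a time at most $N+\ell_n+g_{n-1}$. Integrate with respect to $\nu$, divide by $N$, and let $N\to\infty$.
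\end{proof}

\subsection{Ergodicity}
We use the Liv\v sic regularity theorem \cite{Liv72,ParPol97} in the following form. Consider a locally constant function, with values in the unit circle, on a mixing subshift of finite type. If it is a measurable coboundary for the Parry measure, then its product along every periodic orbit is one.

\begin{proposition}[Ergodicity]\label{p.ergodic}
There are thresholds $\delta_n>0$, each depending only on $a_1,\ldots,a_{n-1}$ and $B_1,\ldots,B_n$, such that $F$ is ergodic for Lebesgue measure whenever $a_n<\delta_n$ for all $n$.
\end{proposition}

\begin{proof}
Let $c_n=\sum_{i\le n}a_i\one_{B_i}$ and let $F_n$ be the corresponding extension. Fix a periodic orbit of the subshift, of period $d$, and let $S_n$ be the sum of $c_n$ along it. By Lemma~\ref{l.atypical}(a), $a_n\le S_n-S_{n-1}\le da_n$. So, if $a_n$ is small, $kS_n\notin\Z$ for $1\le|k|\le n$.

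For these $k$, the function $e^{2\pi ikc_n}$ is not a measurable coboundary. Hence $F_n$ has no nonzero invariant function of the form $g(p)e^{2\pi ik\varphi}$. By the mean ergodic theorem, there is $N_n$ such that the Birkhoff averages of length $N_n$ under $F_n$ of the characters
\[
e^{2\pi i(\langle q,p\rangle+k\varphi)},\qquad q\in\Z^2,\quad|q|\le n,\quad1\le|k|\le n,
\]
have $L^2$-norm less than $1/n$. Since $|c-c_n|\le2a_{n+1}$, their averages under $F$ have norm less than $2/n$, provided that $a_{n+1}<1/(4\pi n^2N_n)$. Thus every character with $k\ne0$ is orthogonal to the $F$-invariant functions. The same holds for the nonconstant characters with $k=0$, since $A$ is ergodic.
\end{proof}

\begin{remark}[Uniqueness of lifts]\label{r.furst}
Suppose that an extension of $(A,m)$ by translations of a torus is ergodic for Lebesgue measure. Then Lebesgue measure is its only invariant probability measure that projects to $m$ \cite{Fur61}. Indeed, the fiber translates of such a measure are invariant and average to Lebesgue measure, which is an extreme point of the set of invariant measures.
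\end{remark}

\section{Walls and discontinuous cocycles}\label{s.walls}

Choose linear coordinates $(x,y)$ near $0\in\T^2$ in which $A(x,y)=(\lambda x,\lambda^{-1}y)$, scaled so that $Q=[-3,3]^2$ is embedded. Put
\[
\Gamma\eqdef(\{0\}\times[-1,1])\cup([-1,1]\times\{0\}).
\]
Every orbit of $A$ in $W^{\rm s}\cup W^{\rm u}$ meets $\Gamma$.

\subsection{Moving the discontinuities}
A \emph{step function} is a finite sum of products $f\one_R$, where $f\in C^\infty(\T^2)$ and $R$ is a rectangle. Such a function is bounded and is continuous outside a finite union of segments. At each point it agrees with one of finitely many smooth functions. For every step function $g$ and every $j\in\Z$ there is a step function $u$ with $g\circ A^j=g+u\circ A-u$.

\begin{lemma}[Normal form]\label{l.normal}
For every cylinder set $B$ there is a finite set $Y\subset(-1,1)$ with the following property. For every $r\in(0,1)$ there is a step function $u$ such that, on $\Omega$,
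\begin{equation}\label{e.normal}
\one_B+u\circ A-u=f+f^{\rm s}\one_{x>0}+f^{\rm u}\one_{y>0}+\sum_{\eta\in Y}f_\eta\one_{x>0}\one_{y>\eta}.
\end{equation}
Here $f$, $f^{\rm s}$, $f^{\rm u}$, and $f_\eta$ are smooth, $f^{\rm s}$ and $f^{\rm u}$ are supported in $(-1,1)^2$, and each $f_\eta$ is supported in $(-r,r)\times(-1,1)$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a rectangle with stable sides in $W^{\rm s}$ and unstable sides in $W^{\rm u}$. It is enough to split $\one_B$ into step functions, each of which takes one of the four forms in \eqref{e.normal} after composition with a power of $A$.

For each corner $z$ of $B$ fix $j$ with $A^jz=(0,\eta)$ and $|\eta|<1$. These heights $\eta$ form $Y$. Near $z$, the function $\one_B$ is the indicator of a quadrant. It is therefore $\pm(\one_{x>0}\one_{y>\eta})\circ A^j$ plus a linear combination of a constant and indicators of half-planes. Subtract $\pm(f_\eta\one_{x>0}\one_{y>\eta})\circ A^j$ from $\one_B$, where $f_\eta$ is a bump function equal to one near $(0,\eta)$ and supported in $(-r,r)\times(-1,1)$.

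After doing this for the four corners, we are left with a function of the following kind. Near each point $z$ it is a smooth function plus terms $g\one_H$, where $g$ is smooth and $H$ is a half-plane bounded by a segment of $W^{\rm s}$ or $W^{\rm u}$ through $z$. If the segment is stable, a positive power of $A$ maps $z$ into $\{0\}\times(-1,1)$. Once the term is cut off close enough to $z$, this power turns it into $\tilde g\one_{x>0}$ or $\tilde g-\tilde g\one_{x>0}$, with $\tilde g$ supported in $(-1,1)^2$. If the segment is unstable, use a negative power. A finite partition of unity completes the proof.
\end{proof}

\subsection{Realization by a smooth flow}
Fix, for the rest of the paper, disjoint closed intervals $I_0<I_1<I_2<I_3$ in $(0,1)$. The interval $I_0$ is reserved for Section~\ref{s.pockets}. We denote by $t$ the last coordinate of $\T^2\times[0,1]$. For a vector field $V$, the function $Vt$ is its $t$-component. An orbit \emph{crosses} if it runs from $t=0$ to $t=1$. We often use that a field of the form $H_x\partial_t-H_t\partial_x$ is divergence free and preserves $H$.

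\begin{proposition}[Realization of cocycles]\label{p.realize}
With each $n\ge1$ and each cylinder set $B_n$ one can associate a step function $u_n$ and a smooth function $v_n$ on $\T^2\times[0,1]$ with the following property. For every sequence $(B_n)_n$ there is a smooth divergence free field $V$ on $\T^2\times[0,1]$ such that:
\begin{enumerate}
\item $V=\partial_t$ and $v_n=0$ for $t\notin I_1\cup I_2\cup I_3$;
\item $Vt\ge0$, the set $\{Vt=0\}$ has volume zero, and $V$ and all $v_n$ vanish on it;
\item if the orbit of $(p,0)$ crosses, then $p\notin\Gamma$ and the orbit ends at $(p,1)$;
\item if moreover $p\in\Omega$, then the time integral of $v_n$ along this orbit is $\one_{B_n}(p)+u_n(Ap)-u_n(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: walls.} Fix a smooth odd function $\varrho$ which is flat at $0$ and satisfies $\varrho'(x)>0$ for $x\ne0$ and $\varrho(x)=x$ for $|x|\ge2$. All cutoff functions below take values in $[0,1]$. Let $\chi$ be a cutoff supported in $(-2,2)$ and equal to one on $[-1,1]$. Let $\kappa$ be a cutoff supported inside $I_1$ and equal to one on an interval $J^{\rm s}$. On $Q\times I_1$ put
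\[
H=x+\chi(y)\kappa(t)(\varrho(x)-x),\qquad V_0=H_x\partial_t-H_t\partial_x.
\]
Define $V_0$ on $Q\times I_2$ in the same way with $x$ and $y$ exchanged, using an interval $J^{\rm u}\subset I_2$. Elsewhere let $V_0=\partial_t$.

We have $H_x\ge0$. Equality holds only if $x=0$ and $\chi(y)\kappa(t)=1$, and then $H_t=0$ as well. Since $H$ and $y$ are first integrals, an orbit that passes through $I_1$ leaves with the coordinates with which it entered. The plane $x=0$ is invariant, so the orbits entering at $\{0\}\times[-1,1]$ do not pass. For $|y|\le1$ and $t\in J^{\rm s}$ we have $V_0=\varrho'(x)\partial_t$, and the entry coordinates of the orbit through $(x,y,t)$ are $(\varrho(x),y)$. The symmetric statements hold for $I_2$.

\smallskip\noindent\emph{Step 2: corners.} Fix disjoint closed intervals $J_0,J_1,\ldots$ in $J^{\rm s}$. Let $Y$ be given by Lemma~\ref{l.normal} for $B_n$. Choose a smooth increasing function $\sigma$ which is the identity outside a compact subset of $(-1,1)$ and fixes each point of $Y$. We require that $\sigma'$ is flat at the points of $Y$ and positive elsewhere. Let $\kappa_n$ be a cutoff supported inside $J_n$ and equal to one on an interval $J_n'$. For small $s>0$ put
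\[
K=y+\chi(x/s)\kappa_n(t)(\sigma(y)-y),\qquad W_n=\varrho'(x)\big((K_y-1)\partial_t-K_t\partial_y\big).
\]
The field $W_n$ is divergence free and supported in $\{|x|\le2s,\ |y|<1,\ t\in J_n\}$. Its $C^n$-norm is at most $Cs^{-n}\|\varrho'\|_{C^n([-2s,2s])}$, which tends to zero with $s$ because $\varrho$ is flat. Fix $s=s_n<1/(2n)$ so that this norm is at most $2^{-n}$. Then
\[
V\eqdef V_0+\sum_{n\ge1}W_n
\]
is smooth and divergence free.

For $t\in J_n$ and $|y|\le1$ we have $V=\varrho'(x)(K_y\partial_t-K_t\partial_y)$, with first integrals $x$ and $K$. Here $K_y\ge0$. Equality holds only at points with $y\in Y$, and at these points $K_t=0$. This proves the assertions about $V$ in (1) and (2). A crossing orbit that has $|y|\le1$ over $J^{\rm s}$ has a constant coordinate $x\neq0$ there. It therefore meets the supports of only finitely many $W_n$, and it leaves each $J_n$ with the coordinates with which it entered. This proves (3).

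\smallskip\noindent\emph{Step 3: the functions $v_n$.} Let $u_n$ be given by Lemma~\ref{l.normal} with $r=\varrho(s_n)$. For an interval $I$, let $b_I$ be a smooth function of $t$ with integral one, supported inside $I$. With the functions from \eqref{e.normal}, define
\begin{align*}
v_n\eqdef{}&b_{I_3}f+b_{J_0}\,\varrho'(x)f^{\rm s}(\varrho(x),y)\one_{x>0}+b_{J^{\rm u}}\,\varrho'(y)f^{\rm u}(x,\varrho(y))\one_{y>0}\\
&+\sum_{\eta\in Y}b_{J_n'}\,\varrho'(x)\sigma'(y)f_\eta(\varrho(x),\sigma(y))\one_{x>0}\one_{y>\eta}.
\end{align*}
Each jump is multiplied by a factor that is flat along it, so $v_n$ is smooth. On the support of the last sum we have $|x|<s_n$ and $t\in J_n'$. There $Vt=\varrho'(x)\sigma'(y)$ and the entry coordinates are $(\varrho(x),\sigma(y))$. Together with Step 1, this shows that every summand is the product of three factors: a function $b_I(t)$, the function $Vt$, and one term of \eqref{e.normal} evaluated at the entry point. This gives (4) and the rest of (1) and (2).
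\end{proof}

\section{Pockets and delays}\label{s.pockets}

In this section we work in $\T^2\times\T\times I_0$, with coordinates $(p,\theta,t)$ and Lebesgue volume.

\subsection{A plug with a prescribed delay}

\begin{lemma}[Delay plug]\label{l.plug}
Let $R=\T^2\times J\times I$, where $J$ and $I$ are closed intervals. Let $E\subset\T^2\times\operatorname{int}J$ be a compact set of three-dimensional volume less than $e$. There is a smooth divergence free field $\Xi$, supported in the interior of $R$, such that:
\begin{itemize}
\item $\partial_t+\Xi$ has positive $t$-component, and each of its orbits leaves $R$ with the coordinates $(p,\theta)$ with which it entered;
\item the orbits entering through $E$ spend time at least $\vol(R)/(4e)$ in $R$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth positive function $\rho$ on $\T^2\times J$ with integral $|J|$, equal to one near the boundary, and at least $|J|/(2e)$ on $E$. By Moser's argument \cite{Mos65}, there is an isotopy $(\Psi_s)_{s\in[0,1]}$, supported in the interior of $\T^2\times J$, with $\Psi_0={\rm id}$ and $\Jac\Psi_1=\rho$. Let $s(t)$ be zero near $\partial I$ and one on the middle half of $I$. Let $\partial_t+\Xi$ be the image of the field $(\Jac\Psi_{s(t)})^{-1}\partial_t$ under the diffeomorphism $(z,t)\mapsto(\Psi_{s(t)}(z),t)$.

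The former field preserves the density $\Jac\Psi_{s(t)}$, so its image is divergence free. The orbit entering at $z$ leaves at $z$ after time $\int_I\Jac\Psi_{s(t)}(z)\,dt$. For $z\in E$ this is at least $|I||J|/(4e)$.
\end{proof}

\subsection{Opening a pocket}

\begin{definition}[Profiles and pockets]
A \emph{profile} is a smooth map $\Theta\colon\T^2\times\T\times I_0\to\T$ with the following properties:
\begin{itemize}
\item $\Theta=\theta$ for $t$ near $\partial I_0$, and $\Theta_\theta\ge0$ everywhere;
\item the zero set of $\Theta_\theta$ is a nonempty finite union of sets $P=\T^2\times J\times I$, called \emph{pockets}, where $J$ and $I$ are nondegenerate closed intervals and the intervals $I$ are pairwise disjoint;
\item on each pocket, $\Theta=w(p)$ for some smooth $w\colon\T^2\to\T$, called its \emph{height}.
\end{itemize}
The \emph{box} of $P$ is $R_P=\T^2\times J\times I^-$, where $I^-$ is the first third of $I$.
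\end{definition}

The divergence free field
\[
X_\Theta\eqdef\Theta_\theta\,\partial_t-\Theta_t\,\partial_\theta
\]
preserves $p$ and $\Theta$, and it vanishes exactly on the pockets. In the next proposition a thin layer of orbits is sent through each pocket. It is important that $\zeta$ and $\Xi_P$ do not depend on $a$.

\begin{proposition}[Opening of pockets]\label{p.pocket}
Consider a profile $\Theta$, a neighborhood $O$ of the union of its pockets, an integer $L\ge1$, a step function $u$, a cylinder set $B'$, and $\varepsilon>0$. There are a smooth real function $\zeta$ supported in $O$ and, for each pocket $P$, a smooth divergence free field $\Xi_P$ supported inside $R_P$, such that the following holds for all small $a>0$.
\begin{enumerate}
\item $\Theta'=\Theta+a\zeta$ is a profile. Its pockets have total volume less than $\varepsilon$, and each lies in a pocket of $\Theta$, over the last third of its $t$-interval.
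\item For every height $w$ of $\Theta$, every $p\in\Omega$, and every integer $0\le j<L$, some height $w'$ of $\Theta'$ satisfies $w'(p)=w(p)+a(j+u(p))$.
\item On $R_P$, the field $X_{\Theta'}$ is a positive constant multiple of $\partial_t$. The field $X_{\Theta'}+a\Xi_P$ has positive $t$-component, and its orbits leave $R_P$ with the coordinates $(p,\theta)$ with which they entered.
\item Let $P=\T^2\times J\times I$ have height $w$. Let $p\in B'\cap\Omega$ and
\[
\theta_0\in w(p)+a\big(u(p)+[-1,L+1]\big).
\]
Then there is $\theta\in\operatorname{int}J$ with $\Theta'(p,\theta,t)=\theta_0$ for all $t\in I^-$. The orbit of $X_{\Theta'}+a\Xi_P$ entering $R_P$ at $(p,\theta)$ stays in $R_P$ for a time at least
\[
\frac{\vol(R_P)}{8a(L+2)\,m(B')}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal F$ be a finite set of smooth functions such that $u$ agrees at each point with one of them. Put $D=L+1+\max_{f\in\mathcal F}\|f\|_\infty$. We work near one pocket $P=\T^2\times J\times I$ at a time.

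Let $\xi(\theta)$ be the increasing affine function that maps $J$ onto $[-D-1,D+1]$, and let $\xi'$ be its slope. Fix a short closed interval $J'\subset\operatorname{int}J$. Choose smooth functions $\xi_-$ and $\xi_+$ on $J$ which equal $\xi$ near $\partial J$, are constant equal to $-D$ and $D$ respectively on $J'$, and have positive derivative outside $J'$. For $0\le j<L$ and $f\in\mathcal F$, let $\xi_{j,f}(p,\theta)$ be the convex combination of $\xi_-(\theta)$ and $\xi_+(\theta)$ whose value on $J'$ is $j+f(p)$. Choose cutoffs $\kappa_{j,f}(t)$ with disjoint supports inside the last third of $I$, each equal to one exactly on a nondegenerate closed interval. On $P$ put
\[
\zeta=\xi+\sum_{j,f}\kappa_{j,f}\,(\xi_{j,f}-\xi).
\]
This equals $\xi$ near $\partial P$. Extend it by $\xi$ to a neighborhood of $P$ and then cut it off. We do this so that the supports for different pockets are disjoint, lie in $O$, and stay away from $t\in\partial I_0$.

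On a neighborhood of the pockets of $\Theta$ we have $\zeta_\theta\ge0$, with equality exactly on the sets $\T^2\times J'\times\{\kappa_{j,f}=1\}$. Outside this neighborhood $\Theta_\theta$ is bounded away from zero. Hence, for small $a$, the map $\Theta'$ is a profile whose pockets are these sets. Their heights are $w+a(j+f)$, and their total volume is small if the intervals $J'$ are short. This proves (1) and (2).

On $R_P$ we have $\Theta'=w(p)+a\xi(\theta)$ and $X_{\Theta'}=a\xi'\partial_t$. Let $E$ be the closure of
\[
\{(p,\theta)\in(B'\cap\Omega)\times J\colon\ \xi(\theta)-u(p)\in[-1,L+1]\}.
\]
By the choice of $D$, it lies in $\T^2\times\operatorname{int}J$. Outside a finite union of segments, $u$ is continuous and membership in $B'$ is locally constant on $\Omega$. So $E$ has volume $(L+2)m(B')/\xi'$. Apply Lemma~\ref{l.plug} to $R_P$ and $E$, with $e$ equal to twice this volume, and put $\Xi_P=\xi'\Xi$. On $R_P$ we then have $X_{\Theta'}+a\Xi_P=a\xi'(\partial_t+\Xi)$. This gives (3) and (4).
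\end{proof}

\section{Construction of the model flow}\label{s.model}

Consider the manifolds
\[
M_4\eqdef\big(\T^2\times\T\times[0,1]\big)\big/\big((p,\theta,1)\sim(Ap,\theta,0)\big),\qquad M_d\eqdef M_4\times\T^{d-4},
\]
with Lebesgue measure as volume. This section proves the following result.

\begin{theorem}\label{t.model}
For every $d\ge4$ there is a $C^\infty$ vector field on $M_d$ for which the volume is solitary and has entropy $\log\lambda$.
\end{theorem}

We fix the quantifiers in Section~\ref{ss.quant} and define the field on $M_4$ in Section~\ref{ss.field}. Its return map and return time are studied in Section~\ref{ss.return}. In Section~\ref{ss.measures} we pass to $M_d$ and determine the invariant measures.

\subsection{Choice of quantifiers}\label{ss.quant}
Let $\Theta_0$ be a profile with one pocket, of height $w=0$. Assume that $B_i$, $\ell_i$, $a_i$, and $\Theta_i$ have been chosen for $i<n$. Then $g_{n-1}$ and $L_n$ are determined by \eqref{e.Lg}. Let $Z_{n-1}$ be the union of the pockets of $\Theta_{n-1}$, and let $\omega_n>0$ be the least volume of one of their boxes. We make four choices, in this order.

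\smallskip\noindent(i) Choose $B_n$ and $\ell_n$ by Lemma~\ref{l.atypical}, with $m(B_n)$ so small that
\begin{equation}\label{e.small}
8n\,a_{n-1}(L_n+2)\,m(B_n')\le\omega_n.
\end{equation}
This is possible because $m(B_n')\le(g_{n-1}+1)m(B_n)$.

\smallskip\noindent(ii) Let $u_n$ and $v_n$ be associated with $B_n$ by Proposition~\ref{p.realize}.

\smallskip\noindent(iii) Apply Proposition~\ref{p.pocket} to $\Theta_{n-1}$, $L_n$, $u_n$, $B_n'$, and $\varepsilon=1/n$. For $O$ take the $1/n$-neighborhood of $Z_{n-1}$, with the boxes of $\Theta_0,\ldots,\Theta_{n-2}$ removed. These boxes are disjoint from $Z_{n-1}$ by item (1) of that proposition. We obtain a function $\zeta_n$ and fields $\Xi_P$, whose sum we call $\Xi_n$.

\smallskip\noindent(iv) Choose $a_n$ with $a_{n-1}/a_n\in\Z$. Take it so small that \eqref{e.an} holds, that $a_n<\delta_n$ in Proposition~\ref{p.ergodic}, that Proposition~\ref{p.pocket} applies with $a=a_n$, and that
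\begin{equation}\label{e.sum}
a_n\big(\|u_n\|_\infty+\|v_n\|_{C^n}+\|\zeta_n\|_{C^n}+\|\Xi_n\|_{C^n}\big)\le2^{-n}a_{n-1}.
\end{equation}
Put $\Theta_n=\Theta_{n-1}+a_n\zeta_n$.

\smallskip
By Proposition~\ref{p.pocket}(2) and induction, for every $n\ge0$, $p\in\Omega$, and $\gamma\in G_n$ there is a height $w$ of $\Theta_n$ with
\begin{equation}\label{e.height}
w(p)=\gamma+\sum_{i\le n}a_iu_i(p).
\end{equation}
Note also that the boxes of all the $\Theta_n$ have pairwise disjoint $t$-intervals.

\subsection{Definition of the vector field}\label{ss.field}
By \eqref{e.sum}, the limit $\Theta=\lim\Theta_n$ exists in the $C^\infty$ topology. Let $V$ be given by Proposition~\ref{p.realize}. Define a vector field on $M_4$ by
\[
X\eqdef\begin{cases}X_\Theta+\sum_na_n\Xi_n&\text{if }t\in I_0,\\[2pt] V+\big(\sum_na_nv_n\big)\partial_\theta&\text{if }t\notin I_0.\end{cases}
\]
Both expressions equal $\partial_t$ near $t\in\partial I_0$, and $X=\partial_t$ near $t=0$. By \eqref{e.sum}, the field $X$ is smooth. It is divergence free, since $V$ and $v_n$ do not depend on $\theta$.

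\begin{lemma}[Zeros]\label{l.zeros}
We have $Xt\ge0$. The set $\{Xt=0\}$ equals $Z(X)$ and has volume zero.
\end{lemma}

\begin{proof}
For $t\notin I_0$ this is Proposition~\ref{p.realize}(2). For $t\in I_0$, the compact sets $Z_n$ decrease to a set $Z_\infty$ of volume zero. On $Z_\infty$ all the fields $X_{\Theta_n}$ and $\Xi_n$ vanish, and hence so does $X$. The supports of $\zeta_n$ and $\Xi_n$ lie within distance $1/n$ of $Z_{n-1}$. So a point outside $Z_\infty$ has a neighborhood that meets only finitely many of them. Moreover, $\Theta=\Theta_n$ on the boxes of $\Theta_{n-1}$, by the choice of $O$. Thus $Xt>0$ outside $Z_\infty$, by Proposition~\ref{p.pocket}(1) and (3).
\end{proof}

\subsection{Return map and return time}\label{ss.return}
Let $\Sigma=\{t=0\}=\T^2\times\T$. Let $\Sigma_*$ be the set of points of $\Sigma$ that return to $\Sigma$ infinitely often in the past and in the future, and let $\tau$ be the return time. By \eqref{e.sum}, the series $u\eqdef\sum_na_nu_n$ converges uniformly. On $\Omega\times\T$ we use the coordinate
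\[
\varphi\eqdef\theta-u(p).
\]
This change of coordinates preserves Lebesgue measure.

\begin{proposition}[Returns]\label{p.return}
The set $\Sigma_*$ is contained in $\Omega\times\T$. In the coordinates $(p,\varphi)$ the return map on $\Sigma_*$ is $F$, and for every $n\ge1$
\[
\tau\ge n\,\frac{a_{n-1}}{a_n}\quad\text{on }\Sigma_*\cap(B_n'\times\Lambda_n).
\]
\end{proposition}

\begin{proof}
Consider the orbit of $(p,\theta_0)\in\Sigma_*$ up to its first return. It is a compact arc disjoint from $Z_\infty$, so it meets only finitely many boxes. For $t\in I_0$, the functions $p$ and $\Theta$ are constant along it outside the boxes. By Proposition~\ref{p.pocket}(3), they have the same values before and after each box. Hence the orbit leaves $I_0$ with coordinates $(p,\theta_0)$.

By Proposition~\ref{p.realize}(3), $p\notin\Gamma$ and the first coordinate of the return point is $Ap$. This applies to all past and future returns, so the $A$-orbit of $p$ misses $\Gamma$ and $p\in\Omega$. By Proposition~\ref{p.realize}(4), the return point is
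\[
\big(Ap,\ \theta_0+c(p)+u(Ap)-u(p)\big).
\]
In the coordinates $(p,\varphi)$ this is the map $F$.

Now let $p\in B_n'$ and $\theta_0-u(p)\in\Lambda_n$. By \eqref{e.layer}, we have $\theta_0\in\gamma+u(p)+[0,L_na_n)$ for some $\gamma\in G_{n-1}$. By \eqref{e.sum}, $\sum_{i>n}a_i\|u_i\|_\infty\le a_n$. So \eqref{e.height} provides a pocket $P$ of $\Theta_{n-1}$ whose height $w$ satisfies
\[
\theta_0\in w(p)+a_n\big(u_n(p)+[-1,L_n+1]\big).
\]
Let $\theta$ be the point given by Proposition~\ref{p.pocket}(4). For each $t$, the circle map $\Theta(p,\cdot,t)$ is monotone of degree one. For $t$ in the interval of $R_P$, it takes the value $\theta_0$ at $\theta$, with positive derivative. Hence it takes this value nowhere else, and our orbit enters $R_P$ at $(p,\theta)$. By Proposition~\ref{p.pocket}(4) and \eqref{e.small}, it stays in $R_P$ for a time at least
\[
\frac{\omega_n}{8a_n(L_n+2)m(B_n')}\ge n\,\frac{a_{n-1}}{a_n}.\qedhere
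\]
\end{proof}

\begin{proposition}[Infinite mean return time]\label{p.infinite}
Let $\nu$ be an ergodic probability measure of the return map on $\Sigma_*$. If its projection to $\T^2$ is not $m$, then $\int\tau\,d\nu=\infty$.
\end{proposition}

\begin{proof}
By Propositions~\ref{p.return} and~\ref{p.counter}, for every $n$ we have
\[
\int\tau\,d\nu\ge n\,\frac{a_{n-1}}{a_n}\,\nu(B_n'\times\Lambda_n)\ge n\,\nu(B_n\times\T).
\]
The projection of $\nu$ is an ergodic measure on $\Omega$ different from $m$. So $\nu(B_n\times\T)\to1$ by Lemma~\ref{l.atypical}.
\end{proof}

\subsection{Invariant measures and entropy}\label{ss.measures}

\begin{proof}[Proof of Theorem~\ref{t.model}]
By Proposition~\ref{p.ergodic}, $F$ is ergodic for Lebesgue measure. It has only countably many eigenvalues. We can therefore choose $\alpha\in\R^{d-4}$ such that the product of $F$ with the translation $T_\alpha$ of $\T^{d-4}$ is ergodic. On $M_d$ consider the smooth divergence free field
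\[
X_d\eqdef X+(Xt)\,\alpha.
\]
For $d=4$ this is just $X$. By Lemma~\ref{l.zeros}, the zero set of $X_d$ is $\{Xt=0\}$ and has volume zero. The return map of $X_d$ on $\Sigma_*\times\T^{d-4}$ is $F\times T_\alpha$, and the return time is $\tau$.

Let $\mu$ be an ergodic measure of $X_d$ that is not a Dirac mass at a zero. Then $\mu(Z(X_d))=0$, and hence $\int Xt\,d\mu>0$. By Birkhoff's theorem, $\mu$-almost every orbit crosses $\{t=0\}$ infinitely often in both time directions. Thus $\mu$ is the suspension of an ergodic probability measure $\nu$ of the return map, and $\int\tau\,d\nu<\infty$. By Proposition~\ref{p.infinite}, $\nu$ projects to $m$. By Remark~\ref{r.furst}, $\nu$ is Lebesgue measure.

There is therefore at most one such $\mu$. The volume is invariant and gives no mass to the zeros, so by the ergodic decomposition it is this measure. This proves (S1) and (S2).

The flux of the volume through $\{t=0\}$ is Lebesgue measure and the total volume is one. Hence $\int\tau\,d\Leb=1$. The return map is an extension of $A$ by translations, so its entropy is $\log\lambda$. By Abramov's formula \cite{Abr59}, the flow has entropy $\log\lambda$ as well.
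\end{proof}

\section{Arbitrary manifolds: Proof of Theorem~\ref{t.main}}\label{s.manifolds}

Let $d=\dim M$. In this section we write $\vol_d$ for the volume form of $M_d$ and $X_d$ for the field of Theorem~\ref{t.model}. The set $N=\{p=0\}\subset M_d$ is a closed submanifold of codimension two. It need not be invariant.

\begin{lemma}[Embedding]\label{l.embed}
There is an open set $U\subset M$ of full volume which is diffeomorphic to $M_d\setminus N$.
\end{lemma}

\begin{proof}
The mapping torus of $A$ on $\T^2\setminus\{0\}$ is the complement of the figure-eight knot in $S^3$; see \cite[Chapter 5]{BurZie03}. It is thus an open subset of full measure of $\R^3$, and $M_d\setminus N$ is an open subset of full measure of $\R^3\times\T^{d-3}$. In polar coordinates, $\R^k\times\T$ is the complement of $\R^{k-1}$ in $\R^{k+1}$. By induction, $\R^3\times\T^{d-3}$ is an open subset of full measure of $\R^d$. Finally, $\R^d$ is diffeomorphic to the complement of the cut locus of a point of $M$, and this complement has full volume.
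\end{proof}

\begin{lemma}[Flattening]\label{l.flat}
There is a diffeomorphism $\Pi\colon U\to M_d\setminus N$ with the following properties. Its Jacobian $\mathcal J>0$ with respect to $\vol$ and $\vol_d$ is bounded, and the field $\mathcal J\cdot\Pi^*X_d$ extends by zero to a smooth field on $M$.
\end{lemma}

\begin{proof}
Let $\beta$ be the contraction of $\vol_d$ with $X_d$. Use polar coordinates $(z,r)\in S\times[0,1)$ on a tubular neighborhood of $N$, where $S$ is the unit normal bundle. The form $\beta$ has degree $d-1>\dim N$, so its pull-back vanishes on the tangent bundle of $S\times\{0\}$. In these coordinates we can therefore write
\[
\beta=r\beta_1+dr\wedge\beta_2,\qquad\vol_d=dr\wedge\beta_3,
\]
where the $\beta_i$ are smooth on $S\times[0,1)$.

Let $g$ be an increasing diffeomorphism of $(0,1)$ which is the identity near $1$. Let $G$ be the diffeomorphism of $M_d\setminus N$ given by $(z,r)\mapsto(z,g(r))$ in the tubular neighborhood and by the identity outside it. Then
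\[
G^*\beta=g\,G^*\beta_1+g'\,dr\wedge G^*\beta_2,\qquad G^*\vol_d=g'\,dr\wedge G^*\beta_3.
\]
Put $S_j=S\times[1/(j+1),1/j]$. On $S_j$, the $C^j$-norms of these two forms tend to zero with the $C^{j+1}$-norm of $g$ on $[1/(j+1),1/j]$. The latter norms can be made smaller than any given positive numbers, simultaneously for all $j\ge3$. To do so, take $g(r)=\int_0^rg'$, where near $0$ the function $g'$ is a locally finite sum of bump functions with small positive coefficients.

Fix a diffeomorphism $\Pi_0\colon U\to M_d\setminus N$ and put $\Pi=G\circ\Pi_0$. The contraction of $\vol$ with $\mathcal J\cdot\Pi^*X_d$ is $\pm\Pi^*\beta$. We can thus choose $g$ so that $\mathcal J$ and $\mathcal J\cdot\Pi^*X_d$ have $C^j$-norm at most $1/j$ on the compact set $\Pi_0^{-1}(S_j)$ for all $j\ge3$. Here norms are measured in a fixed finite atlas of $M$. A point that approaches $M\setminus U$ lies in such sets with $j\to\infty$. Hence all derivatives of the field tend to zero there, and its extension by zero is smooth.
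\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $X'$ be the field on $M$ given by Lemma~\ref{l.flat}. It is divergence free for $\vol$. Its zero set is $(M\setminus U)\cup\Pi^{-1}(Z(X_d))$, which has volume zero.

Let $\mu$ be an ergodic measure of $X'$ that is not a Dirac mass at a zero. It is carried by the invariant set $U\setminus Z(X')$. Since $\mathcal J$ is bounded, $\tilde\mu=\Pi_*(\mathcal J\mu)$ is a finite measure on $M_d$, and it gives no mass to $Z(X_d)$. For every $\phi\in C^\infty(M_d)$ we have
\[
\int X_d\phi\,d\tilde\mu=\int X'(\phi\circ\Pi)\,d\mu=0,
\]
because $\phi\circ\Pi$ and its derivative along $X'$ are bounded. So $\tilde\mu$ is invariant for $X_d$. By Theorem~\ref{t.model}, it is a multiple of $\vol_d=\Pi_*(\mathcal J\vol)$. Hence $\mu=\vol$, and the volume is solitary for $X'$.

By Birkhoff's theorem, the integral of $\mathcal J$ along almost every orbit of $X'$ diverges in both time directions. Thus $\Pi$ identifies the flow of $X'$, modulo null sets, with a time change of the flow of $X_d$. By Abramov's formula, its entropy is $\log\lambda\cdot\int\mathcal J\,d\vol=\log\lambda>0$.
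\end{proof}

\section{Time-$s$ maps: Proof of Corollaries~\ref{c.diffeo} and~\ref{c.gap}}\label{s.cor}

\begin{proof}[Proof of Corollary~\ref{c.diffeo}]
Let $(\Phi^s)_{s\in\R}$ be the flow of a field $X$ as in Theorem~\ref{t.main}. An ergodic flow has ergodic time-$s$ maps for all but countably many $s$ \cite{PugShu71}. Fix such an $s>0$ and let $f=\Phi^s$. Then $\vol$ has positive entropy for $f$. By (S2) the flow has no closed orbit other than its zeros, so $\Fix(f)=Z(X)$.

Let $\nu\in\cM_{\rm erg}(f)$ be different from the Dirac masses at fixed points. Then $\nu(Z(X))=0$. The measure $s^{-1}\int_0^s\Phi^r_*\nu\,dr$ is invariant for the flow and gives no mass to $Z(X)$, so it is $\vol$. Each measure $\Phi^r_*\nu$ is $f$-invariant and $\vol$ is ergodic for $f$. Hence $\Phi^r_*\nu=\vol$ for almost every $r$, and so $\nu=\vol$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.gap}]
The Dirac masses at fixed points form a compact set that does not contain $\vol$. This gives (1). Since $\vol$ has full support, a proper compact invariant set carries no ergodic measures other than these Dirac masses, and they have zero entropy. The variational principle now gives (2) and (3).
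\end{proof}

\end{document}
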